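\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defs}{Definition}[section]
\theoremstyle{definition}
\newtheorem{rmk}{Remark}[section]

\newcommand{\RR}{\mathbb{R}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\Xcal}{\mathcal X}
\newcommand{\Mcal}{\mathcal M}
\newcommand{\rd}{\,\mathrm d}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\theenumi}{\roman{enumi}}

\begin{document}
\numberwithin{equation}{section}

\title[Validity of the steady Prandtl equations]{A criterion for the validity of the Prandtl equations for steady two-dimensional Navier-Stokes flows}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The vanishing viscosity limit of arbitrary steady solutions of the two-dimensional Navier-Stokes equations is studied near a smooth no-slip wall. The velocity is assumed to be bounded and the displacement thickness to be at most of the order of the square root of the viscosity. It is shown that such flows converge in the boundary layer, along subsequences, to attached solutions of the Prandtl equations if and only if stagnant or reversed flow fills a vanishing fraction of the layer. The length of the wall, its curvature and the pressure gradient are unrestricted, and no bound on derivatives of the velocity is assumed. The proof is based on translation-invariant measures which describe the flow at the scale of the layer thickness.
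\end{abstract}

\maketitle

\section{Introduction}

The equations of Prandtl \cite{prandtl} are meant to describe a flow of small viscosity $\nu$ in a layer of thickness $\sqrt\nu$ along a wall. Their rigorous justification is one of the open problems raised in the book of Oleinik and Samokhin \cite{os}. Our purpose is to determine which steady Navier-Stokes flows possessing such a layer are described by attached solutions of these equations.

The formal derivation assumes much more than the thinness of the layer. It supposes that tangential derivatives stay bounded, so that the normal velocity is of order $\sqrt\nu$ and the pressure is constant across the layer. Nothing in the Navier-Stokes equations makes this evident. The layer might contain waves of length $\sqrt\nu$, or oscillate on any scale between $\sqrt\nu$ and $1$, and the resulting Reynolds stresses would change the limit equations.

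The justifications known to us proceed in the opposite direction. They start from a solution of the Prandtl equations, build an approximate solution around it, and use a stability estimate to find a particular Navier-Stokes flow nearby. This was done by Guo and Nguyen \cite{gn} for a moving plate, and by G\'erard-Varet and Maekawa \cite{gvm} and Chen, Wu and Zhang \cite{cwz} for forced shear layers. For a wall at rest and no force, it was done by Guo and Iyer \cite{gi} and Gao and Zhang \cite{gz} on finite intervals, and by Iyer and Masmoudi \cite{im} globally in the downstream direction. These works give existence and rates of convergence, but they do not concern solutions which are not already known to be close to the expansion. The criteria of Kato \cite{kato} and of Constantin, Kukavica and Vicol \cite{ckv} do apply to arbitrary time-dependent solutions, the latter under a condition which limits backflow. They give convergence to the Euler flow and do not identify the flow inside the layer.

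We obtain here a criterion of this second kind for the steady Prandtl equations themselves. The setting is described in Section \ref{secprelim}. We consider any sequence of steady solutions near a smooth wall with bounded velocity, with displacement thickness $O(\sqrt\nu)$, and with a regular outer limit (Definition \ref{deffamily}). No inflow or outflow condition is imposed.

In Section \ref{secest} we bound the dissipation in the layer (Lemma \ref{lemdiss}) and the gradient of the vorticity away from the wall (Lemma \ref{lemvort}). The cutoffs are functions of the stream function, so that no fluid crosses them. In Section \ref{secmeas} we magnify the flow by the factor $\nu^{-1/2}$ in \emph{both} directions and average over the position along the wall. The limit is a translation-invariant measure carried by steady Euler flows in a half-plane (Proposition \ref{propmeas}).

Section \ref{seccarrier} deals with the carriers of this measure when backflow is negligible. We prove that it is carried by shear flows (Theorem \ref{thmshear}), which excludes oscillations of length $\sqrt\nu$. We then prove that the speed on each streamline is determined by the position along the wall (Theorem \ref{thmdet}), which excludes its oscillations on intermediate scales.

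The main results are in Section \ref{secconv}. If backflow is negligible, then the speed converges, as a function of the position along the wall and of the stream function, to a solution of the Prandtl equations in von Mises form (Theorem \ref{thmmain}). A necessary and sufficient condition for convergence in the physical variables follows (Theorem \ref{thmcrit}). Adverse pressure gradients, rotational outer flows, non-monotone profiles and small separation bubbles are all allowed.

These results do not solve the justification problem unconditionally. The bounds on the velocity and on the displacement thickness are hypotheses, which we do not derive from boundary data. Nor do we treat layers with a region of reversed flow of fixed relative size. For the approach to separation within the Prandtl equations, see \cite{dm,dgim}.

\section{Preliminaries}
\label{secprelim}

\subsection{The steady Navier-Stokes equations near a wall}

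We describe the fluid near a smooth arc of the wall by a conformal chart $F$ on a rectangle $Q=(0,L)\times(0,b)$. We assume that $F$ is smooth on $\overline Q$, that $F'\neq0$ on $\overline Q$, and that the side $y=0$ is mapped to the wall. Set
\[ a=|F'|^{-2}, \qquad a_0(x)=a(x,0). \]
For a flat wall one may take $a=1$. We write the viscosity as $\nu=\ep^2$.

Let $\psi$ be the stream function in these coordinates, and let
\[ \bu=(u,v)=(\psi_y,-\psi_x), \qquad q=|\bu|, \qquad \omega=a\Delta\psi. \]
The physical velocity has components $\sqrt a\,\bu$ along the coordinate lines, and $\omega$ is the vorticity up to sign. The Laplacian and the Jacobian change by the same factor under $F$, so the steady Navier-Stokes equations with the no-slip condition become
\begin{equation}
  \label{nse}
  \bu\cdot\nabla\omega=\ep^2\Delta\omega \quad\text{in } Q,
  \qquad \psi=\psi_y=0 \quad\text{on } y=0.
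\end{equation}
We consider solutions $\psi\in C^\infty(\overline Q)$. If $\varphi$ is smooth, has compact support in $(0,L)\times[0,b)$, and satisfies $\varphi=\varphi_y=0$ on $y=0$, then
\begin{equation}
  \label{weak}
  \int_Q \omega\,(\ep^2\Delta\varphi+\bu\cdot\nabla\varphi)\rd x\rd y=0.
\end{equation}
We use the notation $\nabla^\perp=(-\partial_y,\partial_x)$ and the tensor
\[ S=\nabla\psi\otimes\nabla\psi-\tfrac12q^2I=\tfrac12q^2I-\bu\otimes\bu, \]
which satisfies
\begin{equation}
  \label{stress}
  \dv S=\Delta\psi\,\nabla\psi, \qquad S\nabla\psi=\tfrac12q^2\nabla\psi, \qquad
  \omega\,\bu\cdot\nabla\varphi=a\nabla^\perp\varphi\cdot\dv S.
\end{equation}

\subsection{Boundary layer families}

Throughout, $\ep$ runs through a sequence tending to zero.

\begin{defs}
  \label{deffamily}
  A sequence $\psi^\ep$ of solutions of \eqref{nse} is a \emph{boundary layer family} if there are constants $M,c>0$ such that
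  \begin{enumerate}
    \item \label{bound} $|\nabla\psi^\ep|\leq M$ in $Q$;
    \item \label{thick} $\psi^\ep\geq cy-M\ep$ in $Q$;
    \item \label{outer} $\nabla\psi^\ep\to\nabla\psi^E$ in $L^2(Q)$, where $\psi^E\in C^2(\overline Q)$ and $\psi^E(x,0)=0$.
  \end{enumerate}
  We call $U(x)=\psi^E_y(x,0)$ the outer velocity.
\end{defs}

\begin{rmk}
  Condition \eqref{thick} is what we mean by a displacement thickness $O(\sqrt\nu)$. Suppose that \eqref{bound} holds and that $u^E=\psi^E_y$ is positive on $\overline Q$. Then \eqref{thick} follows, by integration in $y$ and with a larger $M$, from either of the usual descriptions of a layer of thickness $\sqrt\nu$:
  \[ \sup_x\int_0^b|u^\ep-u^E|^2\rd y\leq C\ep, \qquad\text{or}\qquad
     \lim_{K\to\infty}\limsup_{\ep\to0}\sup_{y\geq K\ep}|u^\ep-u^E|=0. \]
\end{rmk}

A boundary layer family is fixed from now on. We introduce
\[ Y=y/\ep, \qquad \Psi^\ep=\psi^\ep/\ep, \qquad \Omega^\ep=\ep\Delta\psi^\ep,
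   \qquad D=\ep\nabla=(\ep\partial_x,\partial_Y). \]
Functions on $Q$ are also regarded as functions of $(x,Y)$, and $\iint$ denotes integration with respect to $\mathrm dx\rd Y$. We set $Q_K=(0,L)\times(0,K)$ in these variables. The letter $I$ stands for a compact subinterval of $(0,L)$, and $C$ for constants independent of $\ep$, for $\ep$ small. The superscript $\ep$ is sometimes omitted. By Definition \ref{deffamily},
\begin{equation}
  \label{twosided}
  cY-M\leq\Psi^\ep, \qquad |\Psi^\ep|\leq MY.
\end{equation}
In particular, if $g$ has compact support, then $g(\Psi^\ep)$ vanishes outside some $Q_K$, with $K$ independent of $\ep$.

\begin{defs}
  The family has \emph{negligible backflow} if, for every $K$,
  \begin{equation}
    \label{NB}
    \lim_{\ep\to0}\iint_{Q_K}\max(-u^\ep,0)=0.
  \end{equation}
  It is \emph{attached} if, for every $K$,
  \begin{equation}
    \label{AT}
    \lim_{\delta\to0^+}\limsup_{\ep\to0}\big|\{(x,Y)\in Q_K;\ u^\ep\leq\delta\}\big|=0.
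  \end{equation}
\end{defs}

Since $u^\ep$ is bounded, \eqref{AT} implies \eqref{NB}. Both conditions allow reversed flow on sets whose area is $o(\sqrt\nu)$.

\subsection{The Prandtl equations in von Mises variables}

In the formulation of von Mises (see \cite{os}), the tangential velocity $W$ is a function of $x$ and of the rescaled stream function $s$. In our coordinates the Prandtl equations read
\begin{equation}
  \label{vonmises}
  \partial_x\big(a_0(W^2-U^2)\big)=a_0W\,\partial_s^2(W^2), \qquad W(x,0)=0.
\end{equation}
Indeed, let $\ell$ be the arclength along the wall, so that $\partial_\ell=\sqrt{a_0}\,\partial_x$. In terms of the squared physical speed $w=a_0W^2$ and the Bernoulli pressure $P=-a_0U^2/2$, this is the familiar equation $w_\ell=\sqrt w\,w_{ss}-2P_\ell$.

\begin{defs}
  \label{defprandtl}
  A \emph{Prandtl solution} is a bounded measurable function $W\geq0$ on $(0,L)\times[0,\infty)$ such that $W^{3/2}\in L^2(I;H^1(0,\Lambda))$ for all $I$ and $\Lambda$, $W(x,0)=0$ for almost every $x$, and
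  \begin{equation}
    \label{weakprandtl}
    \int_0^L\!\!\int_0^\infty a_0\Big(\tfrac12(U^2-W^2)\phi_x
      +\tfrac49|\partial_sW^{3/2}|^2\phi+\tfrac13\partial_s(W^3)\phi_s\Big)\rd s\rd x=0
  \end{equation}
  for all $\phi\in C_c^\infty((0,L)\times(0,\infty))$. It is \emph{attached} if $1/W(x,\cdot)$ is locally integrable on $[0,\infty)$ for almost every $x$. In that case its stream function $\Psi^P$ and its velocity $u^P$ are defined by
  \begin{equation}
    \label{physical}
    Y=\int_0^{\Psi^P(x,Y)}\frac{\mathrm ds}{W(x,s)}, \qquad u^P=W(x,\Psi^P).
  \end{equation}
\end{defs}

Relation \eqref{weakprandtl} is \eqref{vonmises} multiplied by $\phi/2$ and integrated by parts. For an attached solution, $u^P>0$ almost everywhere. We always set $W=0$ for $s<0$.

\subsection{Shear profiles}

A \emph{shear profile} is a function $\Psi\in H^2_\loc([0,\infty))$ with $\Psi(0)=\Psi'(0)=0$, $0\leq\Psi'\leq M$, and $\Psi(Y)\geq cY-M$. It may be constant on some intervals. Since $\Psi'$ vanishes on them, the relation
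\[ W_\Psi(\Psi(Y))=\Psi'(Y) \]
defines a continuous function $W_\Psi$ on $[0,\infty)$, with $W_\Psi(0)=0$.

\begin{lem}
  \label{lemchange}
  If $\Psi$ is a shear profile and $W=W_\Psi$, then $W^{3/2}\in H^1_\loc([0,\infty))$. For bounded Borel functions $g$ with compact support,
  \begin{gather*}
    \int g(\Psi)(\Psi')^3\rd Y=\int gW^2\rd s, \qquad
    \int g(\Psi)(\Psi'')^2\rd Y=\frac49\int g\,|\partial_sW^{3/2}|^2\rd s,\\
    \int g(\Psi)(\Psi')^2\Psi''\rd Y=\frac13\int g\,\partial_s(W^3)\rd s.
  \end{gather*}
\end{lem}

\begin{proof}
  The critical values of $\Psi$ form a null set. Outside it, define $h(\Psi(Y))=\frac32\Psi''(Y)/\sqrt{\Psi'(Y)}$. Since $\Psi''=0$ almost everywhere on $\{\Psi'=0\}$, the substitution $s=\Psi(Y)$ gives
  \[ \int gh^2\rd s=\frac94\int g(\Psi)(\Psi'')^2\rd Y, \qquad \int_0^{\Psi(Y)}h\rd s=\Psi'(Y)^{3/2}. \]
  Hence $h=\partial_sW^{3/2}$. The other two formulas follow from the same substitution.
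\end{proof}

\section{Estimates in the layer}
\label{secest}

\subsection{An energy identity between streamlines}

A cutoff at height $y\sim\ep$ in the energy balance produces a convective term which is too large by a factor $1/\ep$. This term disappears if the cutoff depends on the stream function. Truncations of the stream function are a known device for steady planar flows; see \cite{sz} for a recent use.

Fix $\eta\in C_c^\infty([0,b))$ equal to $1$ near $0$. For $\chi\in C_c^\infty(0,L)$ we write
\[ \xi=\chi(x)\eta(y), \qquad Z=a\nabla^\perp\xi. \]

\begin{lem}
  Let $g\in C_c^\infty(\RR)$ and $G(s)=\int_0^sg$. For small $\ep$,
  \begin{multline}
    \label{energy}
    \iint a\chi\,(g\Omega^2+g'q^2\Omega)-\iint a\chi'g\,\big(\tfrac12q^2u+2\ep\Omega v\big)\\
    =\int_Q G\,\big(S:\nabla Z-\ep^2a\Delta\psi\,\Delta\xi\big)\rd x\rd y,
  \end{multline}
  where $G$, $g$ and $g'$ are evaluated at $\Psi^\ep$. As $\ep\to0$, the right-hand side tends to
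  \begin{equation}
    \label{outerlimit}
    -\frac12\int_0^\infty g\rd s\int_0^La_0U^2\chi'\rd x.
  \end{equation}
\end{lem}

\begin{proof}
  The function $\varphi=\xi G(\Psi^\ep)$ is admissible in \eqref{weak}. For small $\ep$ we have $\eta=1$ on the support of $g(\Psi^\ep)$. Thus
  \[ \ep^2\Delta\varphi=\chi(g\Omega+g'q^2)-2\ep\chi'gv+\ep^2G\Delta\xi. \]
  Moreover $\bu\cdot\nabla\varphi=G\,\bu\cdot\nabla\xi$. As $G(\Psi^\ep)$ vanishes on the wall, \eqref{stress} gives
  \[ \int_Q\omega\,\bu\cdot\nabla\varphi=\int_QGZ\cdot\dv S
     =-\int_QG\,S:\nabla Z-\frac12\iint a\chi'gq^2u. \]
  Since $\omega\rd y=a\Omega\rd Y$, we obtain \eqref{energy}.

  One integration by parts shows that the term containing $\Delta\xi$ is $O(\ep)$. By \eqref{twosided}, $G(\Psi^\ep)\to\int_0^\infty g$ boundedly and pointwise in $Q$. Also $S$ converges in $L^1(Q)$ to the tensor $S^E$ of $\psi^E$. On the wall $Z=(0,a_0\chi')$ and $S^E_{22}=U^2/2$, so that
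  \[ \int_QS^E:\nabla Z=-\frac12\int_0^La_0U^2\chi'\rd x-\int_Q\omega^E\bu^E\cdot\nabla\xi. \]
  Passing to the limit in \eqref{weak} for $\varphi\in C_c^\infty(Q)$, with the help of \eqref{stress}, we see that the continuous field $\omega^E\bu^E$ is divergence free. Its normal component vanishes on the wall. Hence the last integral is zero.
\end{proof}

\subsection{Dissipation and vorticity}

The next two estimates require no sign condition.

\begin{lem}
  \label{lemdiss}
  For all $I$ and $K$, $\displaystyle\iint_{I\times(0,K)}|D\bu^\ep|^2\leq C$.
\end{lem}

\begin{proof}
  In \eqref{energy} take $\chi=\chi_1^2$ and $g=\zeta^2$, with $\chi_1\in C_c^\infty(0,L)$ and $\zeta\in C_c^\infty(\RR)$. The integrals on the left extend over a fixed bounded set, the velocity is bounded, and so is the right-hand side. Hence $E=\iint\chi_1^2\zeta(\Psi)^2\Omega^2$ satisfies $E\leq C+C\sqrt E$. In view of \eqref{twosided}, $\Omega^\ep$ is therefore bounded in $L^2(I\times(0,K))$ for all $I$ and $K$.

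  Let $\theta(x,Y)$ be smooth, with compact support in $(0,L)\times[0,\infty)$. The field $\theta\bu$ vanishes on the wall. In the variables $(x/\ep,Y)$, the squared $L^2$ norm of its gradient is then the sum of those of its curl and its divergence. This gives
  \[ \iint|D(\theta\bu)|^2\leq C\iint\big(\theta^2\Omega^2+M^2|D\theta|^2\big)\leq C. \qedhere \]
\end{proof}

\begin{lem}
  \label{lemvort}
  Let $\zeta\in C_c^\infty(0,\infty)$ and $t^\ep_\zeta=\zeta(\Psi^\ep)\Omega^\ep$. Then $t_\zeta^\ep$ and $Dt^\ep_\zeta$ are bounded in $L^2(I\times(0,\infty))$, for every $I$.
\end{lem}

\begin{proof}
  The function $\varpi=a\Omega=\ep\omega$ satisfies $\bu\cdot\nabla\varpi=\ep^2\Delta\varpi$. Let $\theta=\chi(x)\zeta(\Psi^\ep)$ with $\chi\in C_c^\infty(0,L)$. Then $\theta$ has compact support in $Q$, $|D\theta|\leq C$, and $\bu\cdot\nabla\theta=\chi'\zeta u$. Multiplying the equation by $\theta^2\varpi$ and integrating, we find
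  \[ \iint|D(\theta\varpi)|^2=\iint\varpi^2\big(|D\theta|^2+\chi\chi'\zeta^2u\big). \]
  The right-hand side is bounded by Lemma \ref{lemdiss}. Since $a$ is smooth and positive, the result follows.
\end{proof}

\section{Invariant measures on the space of local flows}
\label{secmeas}

Averaging over translations to obtain an invariant measure goes back to Krylov and Bogoliubov \cite{kb}. It is carried out on spaces of Navier-Stokes trajectories in \cite{frt}, and on spaces of magnified patterns by Alberti and M\"uller \cite{am}. We use it with translations along the wall.

\subsection{The space of local flows}

Let $\Xcal$ be the set of functions $\Psi(X,Y)$ on $\RR\times[0,\infty)$ which are Lipschitz with constant $M$ and vanish on $Y=0$. We extend them by zero to $Y<0$, and associate with them $\bu=(\Psi_Y,-\Psi_X)$, $q$ and $S$ as before. We give $\Xcal$ the topology of convergence of $\nabla\Psi$ in $L^2(B_R)$ for every $R$, where $B_R=(-R,R)^2$. It is a Polish space, and convergence in it implies locally uniform convergence. The translations $(\sigma_t\Psi)(X,Y)=\Psi(X+t,Y)$ are continuous on $\Xcal$.

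Let $N_R(\Psi)=\int_{B_R}|\nabla\bu|^2$ if $\bu\in H^1(B_R)$, and $N_R(\Psi)=\infty$ otherwise. This functional is lower semicontinuous. If it is finite for all $R$, then $\bu$ has zero trace on $Y=0$.

Extend $\psi^\ep$ to the upper half-plane by composing it with the nearest-point projection onto $\overline Q$. The \emph{local flow} at $x$ is the element of $\Xcal$ given by
\[ \Psi^\ep_{[x]}(X,Y)=\ep^{-1}\psi^\ep(x+\ep X,\ep Y). \]
We denote by $\mu^\ep$ the image of Lebesgue measure on $[0,L]$ under the map $x\mapsto(x,\Psi^\ep_{[x]})$.

\subsection{Limit measures}

\begin{prop}
  \label{propmeas}
  A subsequence of $\mu^\ep$ converges weakly to a measure $\mu$ on $[0,L]\times\Xcal$ whose first marginal is Lebesgue measure. Moreover:
  \begin{enumerate}
    \item \label{minv} $\mu$ is invariant under $(x,\Psi)\mapsto(x,\sigma_t\Psi)$, for all $t\in\RR$;
    \item \label{mreg} $\int_{I\times\Xcal}N_R\rd\mu<\infty$, for all $I$ and $R$;
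    \item \label{meuler} for $\mu$-almost every $(x,\Psi)$, we have $\Psi\geq cY-M$ for $Y\geq0$, and $\Psi$ is a steady Euler flow, in the sense that
      \begin{equation}
        \label{euler}
        \int S:\nabla\nabla^\perp\varphi\rd X\rd Y=0, \qquad \forall\varphi\in C_c^\infty(\RR\times(0,\infty));
      \end{equation}
    \item \label{myoung} for every $K$ and every continuous function $h$ on $\overline{Q_K}\times\RR^3$,
      \begin{equation}
        \label{young}
        \iint_{Q_K}h(x,Y,\Psi^\ep,\bu^\ep)\to\int\!\!\int_0^1\!\!\int_0^Kh(x,Y,\Psi,\bu)\rd Y\rd X\rd\mu.
      \end{equation}
  \end{enumerate}
\end{prop}

\begin{proof}
  By Lemma \ref{lemdiss} and Fubini's theorem, $\int_{I\times\Xcal}N_R\rd\mu^\ep\leq C(I,R)$ for all but finitely many $\ep$. By Rellich's theorem, the sublevel sets of $N_R$ are totally bounded for the seminorm $\|\nabla\Psi\|_{L^2(B_R)}$. Given $\delta>0$, choose $I$ with $L-|I|<\delta$. For each integer $R\geq1$ there is then a set $\mathcal K_R\subset\Xcal$, totally bounded for that seminorm, with
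  \[ \mu^\ep\big(I\times(\Xcal\setminus\mathcal K_R)\big)<2^{-R}\delta \]
  for all $\ep$. (The finitely many exceptional measures are themselves tight.) The intersection of the $\mathcal K_R$ is relatively compact. Thus the sequence is tight, and Prokhorov's theorem provides $\mu$. Property \eqref{mreg} follows by lower semicontinuity.

  We have $\sigma_t\Psi^\ep_{[x]}=\Psi^\ep_{[x+\ep t]}$. Hence the $\mu^\ep$-integral of a bounded uniformly continuous function changes by $o(1)$ under $\sigma_t$, which proves \eqref{minv}. The inner double integral in \eqref{young} is a bounded continuous function of $(x,\Psi)$. By the same shift in $x$, its $\mu^\ep$-integral differs by $o(1)$ from the left-hand side. This proves \eqref{myoung}.

  Finally, let $x\in I$ and let $\varphi$ be as in \eqref{euler}. In the variables $(X,Y)$, equation \eqref{weak} states that $\Psi=\Psi^\ep_{[x]}$ satisfies
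  \[ \ep\int\nabla\Psi\cdot\nabla(a\Delta\varphi)+\int S:\nabla(a\nabla^\perp\varphi)=0, \]
  where $a=a(x+\ep X,\ep Y)=a_0(x)+O(\ep)$ in $C^1(\supp\varphi)$. So the left-hand side of \eqref{euler}, which is continuous on $\Xcal$, is $O(\ep)$ at $\Psi^\ep_{[x]}$. It therefore vanishes $\mu$-almost everywhere, and it suffices to consider countably many $\varphi$. The inequality $\Psi\geq cY-M$ on each bounded set is a closed condition and passes to the limit.
\end{proof}

We fix such a subsequence and its limit $\mu$.

\section{Carriers of the limit measure}
\label{seccarrier}

\subsection{The limit measure is carried by shear profiles}

The next proof uses the equation satisfied by the direction of a steady Euler flow, as in the works of Hamel and Nadirashvili \cite{hn} and of Gui, Xie and Xu \cite{gxx}, together with a logarithmic cutoff in the manner of Berestycki, Caffarelli and Nirenberg \cite{bcn}. Our flows are only in $H^1_\loc$ and may vanish on large sets, so the direction has to be regularized.

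\begin{thm}
  \label{thmshear}
  If the family has negligible backflow, then, for $\mu$-almost every $(x,\Psi)$, the function $\Psi$ is independent of $X$ and is a shear profile.
\end{thm}

\begin{proof}
  By \eqref{NB}, \eqref{young} and the invariance of $\mu$, almost every $\Psi$ has $u\geq0$. Fix such a $\Psi$ which also satisfies \eqref{euler} and has $N_R(\Psi)<\infty$ for all $R$. Let
  \[ A=u\nabla v-v\nabla u, \qquad\text{so that}\qquad |A|\leq q|\nabla\bu|. \]
  Since $\dv\bu=0$, we have $\bu\cdot\nabla\bu=(-A_2,A_1)$. Thus \eqref{euler} says that $\int A\cdot\nabla\varphi=0$. By density, this holds for all $\varphi\in H^1_0(\RR\times(0,\infty))$ with bounded support.

  For $\delta>0$, set
  \[ \Theta=\arctan\frac v{u+\delta}, \qquad d_\delta=(u+\delta)^2+v^2\geq q^2+\delta^2. \]
  Then $|\Theta|\leq\pi/2$, $\Theta$ has zero trace, and $\nabla\Theta=(A+\delta\nabla v)/d_\delta$. Take $\varphi=\rho^2\Theta$, with $\rho$ Lipschitz and compactly supported in $\RR^2$. Young's inequality gives
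  \[ \frac12\int\rho^2\frac{|A|^2}{d_\delta}\leq\int\rho^2\frac{\delta q}{q^2+\delta^2}|\nabla\bu|^2
     +\frac{\pi^2}2\int d_\delta|\nabla\rho|^2. \]
  The first term on the right tends to zero with $\delta$, by dominated convergence. Hence
  \[ \int_{\{q>0\}}\rho^2\frac{|A|^2}{q^2}\leq\pi^2M^2\int|\nabla\rho|^2. \]
  Choose $\rho$ radial, equal to $1$ for $r\leq R$, to $2-\log r/\log R$ for $R\leq r\leq R^2$, and to $0$ beyond. The right-hand side is $O(1/\log R)$, so $A=0$.

  In particular $\partial_X(uv)+\partial_Y(v^2)=A_1=0$. Let $\rho_1\in C_c^\infty(\RR)$ be nonnegative, with integral $1$. Testing with $\rho_1(X/R)\max(K-Y,0)$, and using that $v$ has zero trace, we get
  \[ \int_\RR\int_0^K\rho_1(X/R)\,v^2\rd Y\rd X=\frac1R\int_\RR\int_0^K\rho_1'(X/R)(K-Y)\,uv\rd Y\rd X. \]
  The right-hand side is bounded independently of $R$ and $\Psi$. We now integrate with respect to $\mu$. By invariance, the left-hand side becomes
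  \[ R\int\!\!\int_0^1\!\!\int_0^Kv^2\rd Y\rd X\rd\mu. \]
  Letting $R\to\infty$ and using invariance again, we conclude that $v=-\Psi_X=0$ for almost every $\Psi$. The other properties of a shear profile are contained in Proposition \ref{propmeas}.
\end{proof}

\subsection{The speed is determined by the position along the wall}

Theorem \ref{thmshear} leaves open the possibility that the layer alternates between different shear profiles, over distances much longer than $\ep$ and much shorter than $1$. The energy identity and the no-slip condition force these profiles to have the same speed on each streamline.

\begin{thm}
  \label{thmdet}
  If the family has negligible backflow, then there is a measurable function $W(x,s)$, continuous in $s$, such that $W_\Psi=W(x,\cdot)$ for $\mu$-almost every $(x,\Psi)$.
\end{thm}

\begin{proof}
  Let $G\in C_c^\infty(0,\infty)$ and $g=G'$. All the integrands in \eqref{energy} are then supported in some $Q_K$, where $Z=(0,a\chi')$. With integrals over $0<Y<K$, define the following functions of $x$:
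  \begin{align*}
    f^\ep&=\int a(g\Omega^2+g'q^2\Omega)\rd Y, &
    m^\ep&=\frac12\int agq^2u\rd Y,\\
    r^\ep&=\int\big(2ag\Omega v+G(a_xS_{21}+a_yS_{22})\big)\rd Y, &
    k^\ep&=\int aG(uv+\ep\Omega)\rd Y.
  \end{align*}
  Since $S_{21}=-uv$ and $\chi$ is arbitrary, \eqref{energy} becomes
  \begin{equation}
    \label{balance}
    \frac{\mathrm d}{\mathrm dx}\Big(m^\ep+\ep r^\ep+\ep\frac{\mathrm dk^\ep}{\mathrm dx}\Big)=-f^\ep.
  \end{equation}
  By Lemma \ref{lemdiss}, $f^\ep$ and $r^\ep$ are bounded in $L^1(I)$ for every $I$.

  Take $\rho\in C_c^\infty(0,1)$ with integral $1$, and average the quantity in parentheses over a length $\ep$:
  \[ n^\ep(x)=\int\Big(\rho(X)\,(m^\ep+\ep r^\ep)(x+\ep X)-\rho'(X)\,k^\ep(x+\ep X)\Big)\rd X. \]
  By \eqref{balance}, the derivative of $n^\ep$ is bounded in $L^1(I)$. On the other hand,
  \[ n^\ep(x)=\Mcal(x,\Psi^\ep_{[x]})+O(\ep) \quad\text{in } L^1(I), \]
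  where $\Mcal$ is the bounded continuous function on $[0,L]\times\Xcal$ given by
  \[ \Mcal(x,\Psi)=a_0(x)\int_0^1\!\!\int_0^K\Big(\tfrac12\rho(X)g(\Psi)q^2u-\rho'(X)G(\Psi)uv\Big)\rd Y\rd X. \]
  So $n^\ep$ is bounded in $W^{1,1}(I)$, and a subsequence converges in $L^1(I)$ to some $n$. For any continuous $\tilde n$ on $I$, along this subsequence,
  \[ \int_{I\times\Xcal}|\Mcal-\tilde n(x)|\rd\mu=\lim\int_{I\times\Xcal}|\Mcal-\tilde n(x)|\rd\mu^\ep=\|n-\tilde n\|_{L^1(I)}. \]
  Letting $\tilde n\to n$ in $L^1(I)$, we find that $\Mcal(x,\Psi)=n(x)$ almost everywhere on $I\times\Xcal$. By Theorem \ref{thmshear} and Lemma \ref{lemchange}, $\Mcal=\frac12a_0\int G'W_\Psi^2\rd s$ almost everywhere. Thus $\int G'W_\Psi^2\rd s$ agrees $\mu$-almost everywhere with a function of $x$ alone.

  Disintegrate $\mu$ into probability measures $\mu_x$ on $\Xcal$, and let $G$ range over a countable dense set of test functions. For almost every $x$ there is a set of full $\mu_x$-measure such that $W_\Psi^2-W_{\tilde\Psi}^2$ is constant on $(0,\infty)$ for any two of its elements $\Psi,\tilde\Psi$. Both functions are continuous and vanish at $s=0$, so they are equal. We may therefore take $W(x,s)=\int W_\Psi(s)\rd\mu_x(\Psi)$.
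\end{proof}

\section{Convergence to Prandtl solutions}
\label{secconv}

\subsection{Limits of the viscous terms}

The identity \eqref{energy} is quadratic in the vorticity. The next lemma shows that no dissipation is lost in the limit on the streamlines $\Psi>0$.

\begin{lem}
  \label{lemlimit}
  Suppose that the family has negligible backflow. Let $\zeta,\tilde\zeta\in C_c^\infty(0,\infty)$, and let $h(x,s,\bu)$ be continuous and vanish for $x$ outside some $I$. For a shear profile $\Psi$, write $t_\zeta=\zeta(\Psi)\Psi''$. Then
  \begin{align*}
    \iint h(x,\Psi^\ep,\bu^\ep)\,t^\ep_\zeta&\to\int\!\!\int_0^\infty h(x,\Psi,(\Psi',0))\,t_\zeta\rd Y\rd\mu,\\
    \iint h(x,\Psi^\ep,\bu^\ep)\,t^\ep_\zeta t^\ep_{\tilde\zeta}&\to\int\!\!\int_0^\infty h(x,\Psi,(\Psi',0))\,t_\zeta t_{\tilde\zeta}\rd Y\rd\mu.
  \end{align*}
  Moreover,
  \begin{equation}
    \label{h1limit}
    \int_{I\times\Xcal}\|t_\zeta\|^2_{H^1(0,\infty)}\rd\mu<\infty.
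  \end{equation}
\end{lem}

\begin{proof}
  Let $\kappa_\delta$ be a standard mollifier on $\RR^2$, with $\delta<1$. Extend $t^\ep_\zeta$ by zero to $Y<0$, and set
  \[ t^{\ep,\delta}_\zeta(x,Y)=\int\kappa_\delta(X',Y')\,t^\ep_\zeta(x-\ep X',Y-Y')\rd X'\rd Y'. \]
  These functions vanish for $|Y|$ larger than a fixed constant. By Lemma \ref{lemvort},
  \begin{equation}
    \label{mollify}
    \|t^{\ep,\delta}_\zeta-t^\ep_\zeta\|_{L^2(I\times\RR)}\leq C\delta, \qquad
    \|\partial_Yt^{\ep,\delta}_\zeta\|_{L^2(I\times\RR)}\leq C.
  \end{equation}
  For $\Psi\in\Xcal$, let
  \[ T^\delta_\zeta\Psi=\kappa_\delta*\big(\dv(\zeta(\Psi)\nabla\Psi)-\zeta'(\Psi)|\nabla\Psi|^2\big). \]
  For fixed $\delta$, this is a bounded continuous map from $\Xcal$ to $C^1(\overline{B_R})$, for every $R$. For $x\in I$, $(X,Y)\in B_R$ and small $\ep$, we have
  \[ t^{\ep,\delta}_\zeta(x+\ep X,Y)=(T^\delta_\zeta\Psi^\ep_{[x]})(X,Y). \]
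  As in the proof of \eqref{young}, the two limits in the statement therefore hold with $t^{\ep,\delta}$ in place of $t^\ep$ and $T^\delta\Psi$ in place of $t$. In the same way, the second bound in \eqref{mollify} passes to $\partial_YT_\zeta^\delta\Psi$.

  For a shear profile, $T^\delta_\zeta\Psi$ is a mollification of $t_\zeta$ in $Y$. It converges to $t_\zeta$ in $L^2(\mathrm dY\rd\mu)$ over $x\in I$, by Proposition \ref{propmeas}\,\eqref{mreg} and dominated convergence. We conclude by letting $\delta\to0$ and using \eqref{mollify}.
\end{proof}

\subsection{Convergence in von Mises variables}

\begin{thm}
  \label{thmmain}
  Let $\psi^\ep$ be a boundary layer family with negligible backflow. Then there are a subsequence and a Prandtl solution $W$, with outer velocity $U$, which have the following properties.
  \begin{enumerate}
    \item \label{cvel} For every $K$, $u^\ep-W(x,\Psi^\ep)\to0$ and $v^\ep\to0$ in $L^2(Q_K)$.
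    \item \label{cvort} For every $I$ and every $\zeta\in C_c^\infty(0,\infty)$,
      \[ \zeta(\Psi^\ep)\big(\Omega^\ep-\tfrac12\partial_s(W^2)(x,\Psi^\ep)\big)\to0 \quad\text{in } L^2(I\times(0,\infty)). \]
    \item \label{creg} After modification for a null set of $x$, $W$ is continuous on $(0,L)\times(0,\infty)$ and satisfies the equation in \eqref{vonmises} classically wherever $W>0$.
    \item \label{cmatch} If $\|\nabla\psi^\ep-\nabla\psi^E\|_{L^2(Q)}=O(\nu^{1/4})$, then $W$ matches the outer flow, in the sense that $W-U\in L^2((0,L)\times(0,\infty))$.
  \end{enumerate}
\end{thm}

\begin{proof}
  Let $W$ be given by Theorem \ref{thmdet}. It satisfies $0\leq W\leq M$ and $W(x,0)=0$. By Lemma \ref{lemchange} and Proposition \ref{propmeas}\,\eqref{mreg}, $W^{3/2}\in L^2(I;H^1(0,\Lambda))$ for all $I$ and $\Lambda$.

  Take $g\in C_c^\infty(0,\infty)$ in \eqref{energy}. On the left, $a$ may be replaced by $a_0$ and the term $2\ep\Omega v$ may be dropped, with an error $O(\ep)$. We have $g'\Omega=t^\ep_{g'}$, and $g\Omega^2=t^\ep_gt^\ep_\zeta$ if $\zeta=1$ on $\supp g$. Lemma \ref{lemlimit}, \eqref{young} and \eqref{outerlimit} then give
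  \begin{multline}
    \label{limitenergy}
    \int a_0\chi\int_0^\infty\big(g(\Psi)(\Psi'')^2+g'(\Psi)(\Psi')^2\Psi''\big)\rd Y\rd\mu\\
    +\frac12\int_0^L\!\!\int_0^\infty a_0\chi'g\,(U^2-W^2)\rd s\rd x=0.
  \end{multline}
  By Lemma \ref{lemchange} and Theorem \ref{thmdet}, this is \eqref{weakprandtl} for $\phi=\chi(x)g(s)$. Sums of such products are dense among test functions, so $W$ is a Prandtl solution.

  To prove \eqref{cvel}, apply \eqref{young} to $h=|u-\tilde W(x,\Psi)|^2+v^2$, with $\tilde W$ continuous. Since $\bu=(W(x,\Psi),0)$ almost everywhere for $\mu$, we get
  \[ \limsup_{\ep\to0}\iint_{Q_K}\big(|u^\ep-W(x,\Psi^\ep)|^2+|v^\ep|^2\big)\leq4K\int_0^L\sup_{|s|\leq MK}|W-\tilde W|^2\rd x. \]
  The right-hand side can be made arbitrarily small, because $W$ belongs to $L^2(0,L;C([-MK,MK]))$.

  Next, by \eqref{h1limit}, almost every profile has $\Psi''\in H^1_\loc(\{\Psi>0\})$. In particular $\Psi''$ is continuous there, and it vanishes on the intervals where $\Psi$ is constant. It follows that $\tau=\frac12\partial_s(W^2)$ is continuous in $s>0$, that $\Psi''=\tau(x,\Psi)$ where $\Psi>0$, and that
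  \begin{equation}
    \label{taubound}
    \tau\in L^2(I;C(J)) \quad\text{for every compact } J\subset(0,\infty).
  \end{equation}
  Let $\chi\in C_c^\infty(0,L)$ be nonnegative and let $\tilde\tau$ be continuous. Expanding the square and using Lemma \ref{lemlimit} and \eqref{young}, we find
  \[ \iint\chi\,\zeta(\Psi^\ep)^2\big(\Omega^\ep-\tilde\tau(x,\Psi^\ep)\big)^2
     \to\int\chi\int_0^\infty\zeta(\Psi)^2(\tau-\tilde\tau)^2(x,\Psi)\rd Y\rd\mu. \]
  Approximating $\tau$ by $\tilde\tau$ in the spaces \eqref{taubound} proves \eqref{cvort}.

  We turn to \eqref{creg}. The first inner integral in \eqref{limitenergy} equals $-\int\Psi'''g(\Psi)\Psi'\rd Y$. If $\supp g\subset J$, its absolute value is at most
  \[ M^{1/2}\,\|\Psi'''\|_{L^2(\{\Psi\in J\})}\,\|g\|_{L^2}. \]
  Together with \eqref{h1limit}, this shows that $z=a_0(W^2-U^2)$ has $z_x\in L^2_\loc$. Consider a rectangle $\mathcal R$ inside $I\times J$, with sides $\delta^{3/2}$ in $x$ and $\delta$ in $s$. By the Poincar\'e inequality and \eqref{taubound}, the mean oscillation of $z$ on $\mathcal R$ is at most
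  \[ \frac C{|\mathcal R|}\int_{\mathcal R}\big(\delta^{3/2}|z_x|+\delta|z_s|\big)
     \leq C\big(\delta^{3/2}\delta^{-5/4}+\delta\,\delta^{-3/4}\big)=2C\delta^{1/4}. \]
  Summing over dyadic values of $\delta$, as in Campanato's criterion, we see that $z$, and hence $W$, is locally H\"older continuous. On the open set $\{W>0\}$, relation \eqref{weakprandtl} now says that $z_{ss}\in L^2_\loc$ and $z_x=Wz_{ss}$. This linear equation is locally uniformly parabolic with a H\"older coefficient, so $z$ is a classical solution by interior regularity \cite[Chapter IV]{lsu}.

  Finally, under the hypothesis of \eqref{cmatch}, \eqref{young} gives $\int\!\int_0^K|\Psi'-U|^2\rd Y\rd\mu\leq C$, with $C$ independent of $K$. Since $\mathrm ds=\Psi'\rd Y\leq M\rd Y$, we obtain $\int_0^L\!\int_0^\infty|W-U|^2\rd s\rd x\leq MC$.
\end{proof}

\begin{rmk}
  Since $W\geq0$, conclusion \eqref{cvel} implies \eqref{NB} along the subsequence. So the hypothesis of Theorem \ref{thmmain} is also necessary. Passing to a subsequence cannot be avoided, because no inflow profile has been prescribed.
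\end{rmk}

\subsection{Convergence in physical variables}

The von Mises variables do not see a strip of fluid at rest, since such a strip carries no flux. Condition \eqref{AT} excludes these strips and leads to the following criterion.

\begin{thm}
  \label{thmcrit}
  For a boundary layer family, the following statements are equivalent.
  \begin{enumerate}
    \item \label{critA} The family is attached, that is, \eqref{AT} holds.
    \item \label{critB} Every subsequence has a further subsequence along which
      \[ \bu^\ep(x,\sqrt\nu\,Y)\to(u^P(x,Y),0) \quad\text{in } L^2(Q_K), \text{ for every } K, \]
      where $u^P$ is the velocity of an attached Prandtl solution with outer velocity $U$.
  \end{enumerate}
\end{thm}

\begin{proof}
  Assume \eqref{critA}. Every subsequence is again attached and has negligible backflow. Let $\mu$ and $W$ be obtained from it as above. Apply \eqref{young} to a continuous function $h(u)$ with values in $[0,1]$, equal to $1$ at $u=0$ and to $0$ for $u\geq\delta$. Letting $\delta\to0$ and using \eqref{AT}, we find
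  \[ \int\big|\{Y\in(0,K);\ \Psi'(Y)=0\}\big|\rd\mu=0. \]
  Thus, for $\mu$-almost every $(x,\Psi)$, we have $\Psi'=W(x,\Psi)>0$ for almost every $Y$. The substitution $s=\Psi(Y)$ gives
  \[ \int_0^{\Psi(Y)}\frac{\mathrm ds}{W(x,s)}=Y, \qquad \forall Y\geq0. \]
  Since $\Psi$ is unbounded, $W$ is attached. Comparing with \eqref{physical}, we see that $\Psi=\Psi^P(x,\cdot)$ and $\Psi'=u^P(x,\cdot)$ for $\mu$-almost every $(x,\Psi)$. For any continuous $\tilde u$ on $\overline{Q_K}$, \eqref{young} now yields
  \[ \iint_{Q_K}\big(|u^\ep-\tilde u|^2+|v^\ep|^2\big)\to\iint_{Q_K}|u^P-\tilde u|^2. \]
  Letting $\tilde u\to u^P$ in $L^2(Q_K)$ proves \eqref{critB}.

  Conversely, suppose that \eqref{AT} fails. Then there are $K,\alpha>0$ and sequences $\ep_j\to0$, $\delta_j\to0$ such that $u^{\ep_j}\leq\delta_j$ on a subset of $Q_K$ of measure at least $\alpha$. No subsequence of $u^{\ep_j}$ can converge in $L^2(Q_K)$ to a function which is positive almost everywhere. Hence \eqref{critB} fails.
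\end{proof}

\begin{rmk}
  The vorticity converges, in the sense of Theorem \ref{thmmain}\,\eqref{cvort}, only away from the streamline $\Psi=0$. We do not prove that the skin friction converges, and the method gives no rate of convergence.
\end{rmk}

\end{document}
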